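# Smooth implosion profiles in every dimension and for every adiabatic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every dimension $d\ge2$ and every $\gamma>1$ we construct infinitely many smooth, radial, self-similar imploding solutions of the isentropic Euler equations. This removes all the hypotheses on $(d,\gamma)$ from the theorem of Merle, Raphaël, Rodnianski and Szeftel. We also classify the smooth profiles with speed close to and below the critical one, and prove an asymptotic quantization law for their speeds. The proof uses no computer assistance.

## 1. Introduction

Let $d\ge 2$, $\gamma>1$ and $\ell=2/(\gamma-1)$. Consider
$$\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u+\nabla\rho^{\gamma-1}=0,\qquad y\in\mathbb R^d .$$
For $r>1$ and $t<0$, the ansatz
$$\rho=(r^{-1}|t|^{1/r-1})^{\ell}\hat\rho(Z),\qquad u=r^{-1}|t|^{1/r-1}\hat u(Z),\qquad Z=y/|t|^{1/r}$$
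leads to
$$\ell(r-1)\hat\rho+Z\cdot\nabla\hat\rho+\nabla\cdot(\hat\rho\hat u)=0,\qquad (r-1)\hat u+(Z+\hat u)\cdot\nabla\hat u+\nabla\hat\rho^{\gamma-1}=0. \tag{1.1}$$
A *profile of speed $r$* is a spherically symmetric $C^\infty(\mathbb R^d)$ solution of (1.1) with $\hat\rho>0$. We impose no condition at infinity, and we identify profiles related by the scaling $(c^{-\ell}\hat\rho(cZ),c^{-1}\hat u(cZ))$. Put
$$r^*=\frac{d+\ell}{\ell+\sqrt d},\qquad r_+=1+\frac{d-1}{(1+\sqrt\ell)^2},\qquad r_c=\begin{cases}r^*,&\ell\le d,\\ r_+,&\ell\ge d.\end{cases}$$
One has $r^*\le r_+$, with equality only for $\ell=d$. For $1<r<r_c$, let $k(r)>1$ be the ratio of the eigenvalues at the sonic point (see §2). It is an explicit algebraic function, and $k(r)\to\infty$ as $r\uparrow r_c$.

### Previous results

* Merle, Raphaël, Rodnianski and Szeftel [1] constructed decaying profiles with speeds $r_n\uparrow r_c$ under three hypotheses: $\ell\ne d$; a sign condition $\nu_\infty(d,\ell)>0$, automatic for $d=2,3$; and the non-vanishing of a series $S_\infty(d,\ell)$. The last was checked numerically at some parameter values. By analyticity, this covers all $\ell$ outside an unspecified countable set when $d=2,3$.
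* Buckmaster, Cao-Labora and Gómez-Serrano [3] obtained, for $d=3$, one profile for every $\gamma>1$ and infinitely many for $\gamma=7/5$.
* Shao, Wang, Wei and Zhang [4] obtained infinitely many for $d=3$ and $\gamma=5/3$.

The proofs in [3, 4] are computer-assisted. The exceptional set of [1] still appears in recent applications such as [7, §9]. The smooth implosions of Chen, Shkoller and Vicol [6] are non-isentropic and do not solve (1.1).

### New results

**Theorem 1.** *Let $d\ge2$ and $\gamma>1$ be arbitrary. There are $\vartheta\in\mathbb R$ and an increasing sequence $r_n\uparrow r_c$, $n\ge n_0$, with the following properties.*

*(a) Existence. For each $r=r_n$ there is a real-analytic profile. For some $\rho_*>0$ and $u_*\in\mathbb R$ it satisfies, as $|Z|\to\infty$,*
$$\hat\rho=\big(\rho_*+O(|Z|^{-r})\big)|Z|^{-\ell(r-1)},\qquad \hat u=\big(u_*+O(|Z|^{-r})\big)|Z|^{-r}Z. \tag{1.2}$$

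*(b) Classification. These are the only profiles with speed in $[r_{n_0},r_c)$.*

*(c) Quantization. One has $k(r_n)=2n+\vartheta+O(1/n)$. In particular $r_c-r_n\asymp n^{-1}$ if $\ell\le d$, and $r_c-r_n\asymp n^{-2}$ if $\ell>d$.*

Part (a) is the main theorem of [1] with its three hypotheses removed. It includes, for example, the shallow water case $d=\gamma=2$, which none of [1, 3, 4] covers. The main theorems of those papers have no counterpart of (b) or (c).

**Corollary 2.** *For every $5/3\le\gamma<1+2/\sqrt3$, the Navier–Stokes system*
$$\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \rho(\partial_tu+u\cdot\nabla u)+\gamma^{-1}\nabla\rho^\gamma=\Delta u$$
*on $\mathbb R^3$ or $\mathbb T^3$ has smooth initial data, with density bounded away from zero, whose solution implodes in finite time.*

In this range, implosion was known outside the exceptional set of [1] (see [2, 5]) and for $\gamma=5/3$ (see [4]). We make no new claim about Navier–Stokes for $\gamma<5/3$. The constants $n_0$ and $\vartheta$ in Theorem 1 are not explicit.

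### Method

We do not prove that $S_\infty\neq0$; the argument does not need it. We continue a saddle separatrix around the sonic point in the complex domain and compare it with the orbit coming from $Z=0$. This defines a complex number $T(r)$. When $T(r)\neq0$ and $k(r)>2$, a profile exists exactly if
$$e^{-i\pi k(r)}T(r)>0 .$$
The mismatch between the two curves is quasi-analytic in $r$, and it cannot vanish near $r=1$. Hence it vanishes to at most finite order at $r_c$. It follows that $\arg T$ converges while $k\to\infty$, which gives the theorem.

The phase portrait goes back to Guderley, and the degenerating "eye" is from [1]. Kristiansen and Szmolyan [8] interpreted the mechanism of [1] as the unfolding of a saddle-node. Our complex continuation is in the spirit of the analytic theory of such unfoldings [9], and Lemma 8 is a form of classical Gevrey asymptotics. We use the analytic dependence of solutions and unstable manifolds on parameters, and the Poincaré–Dulac theorem [10].

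## 2. The phase portrait

Set $x=\log|Z|$, $\hat u=-w(x)Z$ and $\hat\rho^{1/\ell}=\sqrt{\ell/2}\,|Z|\sigma(x)$. Primes denote $d/dx$. Write $v=1-w$, $S=\sigma^2$, and
$$X=dw-\ell(r-1),\qquad Y=\ell v-X=\ell r-(d+\ell)w,\qquad A=wv(r-w),$$
$$P=(r-1)(w+\ell v)-(d-1)wv,\qquad B=v^2+P/\ell .$$
As in [1], equation (1.1) implies
$$\Delta w'=-\Delta_1,\quad \Delta\sigma'=-\Delta_2,\qquad \Delta=v^2-S,\quad\Delta_1=A-XS,\quad\Delta_2=\sigma(B-S), \tag{2.1}$$
and is equivalent to (2.1) where $\Delta\ne0$. Direct expansion gives
$$A=Xv^2+vP=XB+PY/\ell. \tag{2.2}$$

### 2.1. Nullclines

Let $1<r\le r_+$. Denote the zeros of $X$ and $Y$ by $w_e$ and $w_5$.

With $\alpha=w/v$, the equation $P=0$ reads
$$r-1=\frac{(d-1)\alpha}{(\alpha+\ell)(\alpha+1)}.$$
On $\alpha>0$ the right side has a nondegenerate maximum $r_+-1$ at $\alpha=\sqrt\ell$. So $P$ has roots $0<w_-\le w_+<1$, with $\alpha_-\le\sqrt\ell\le\alpha_+$. Near $r_+$ they are holomorphic in $\sqrt{r_+-r}$, and $w_+-w_-$ has a simple zero in this variable. By (2.2), $X(w_-)>0$, so $w_e<w_-$.

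Since $r\le r_+<(d+\ell)/(\ell+1)$, we have $w_5<1$ and
$$\ell B_w(w_5)=r\Big(\ell+1-\frac{2\ell}{d+\ell}\Big)-(d+\ell)<0 .$$
By (2.2), $B(w_5)=\sigma_5^2$, where $\sigma_5=r\sqrt d/(d+\ell)$. Since $B$ is convex, $B>0$ and $B_w<0$ for $w\le w_5$. Also
$$P(w_5)=-\ell\,(1-r/r^*)(1-w_5+\sigma_5), \tag{2.3}$$
and at $r=r^*$ the point $w_5$ corresponds to $\alpha=\ell/\sqrt d$. Therefore:

* If $r<r^*$, then $w_-<w_5<w_+$.
* If $r=r^*$, then $w_5=w_-$ for $\ell\le d$, and $w_5=w_+$ for $\ell\ge d$.
* If $\ell>d$ and $r^*<r\le r_+$, then $w_+<w_5$.

For $\ell=d$ one has $w_5=r/2=(w_-+w_+)/2$.

Put $w_s=\min(w_+,w_5)$. The function $S_1=A/X=(w/X)\,v\,(r-w)$ is strictly decreasing on $(w_e,1)$. Define
$$E=S_1-B=\frac{PY}{\ell X}=\frac{(d-1)(d+\ell)}{\ell X}(w-w_-)(w-w_+)(w_5-w). \tag{2.4}$$
For $1<r<r_c$, we have $E>0$ on $(w_e,w_-)$ and $E<0$ on $(w_-,w_s)$.

### 2.2. A coordinate between the nullclines

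Write $S=B+E\theta$. Then $\Delta_1=XE(1-\theta)$ and $\Delta=-P(X+Y\theta)/(\ell X)$. The orbits of (2.1) satisfy
$$E\frac{d\theta}{dw}=H(w,\theta),\qquad w'=\frac{XY(1-\theta)}{X+Y\theta}, \tag{2.5}$$
where
$$H=-B_w-E_w\theta-\frac{2(B+E\theta)\theta}{X(1-\theta)}=-B_w-\Big(E_w+\frac{2B}{X}\Big)\theta-\frac{2S_1}{X}\frac{\theta^2}{1-\theta}.$$
In the *strip* $w_e<w<w_s$, $0<\theta<1$, we have $S>0$ and $w'>0$. We regard the graphs $\theta(w)$ as orbits of
$$\dot w=E(w),\qquad\dot\theta=H(w,\theta). \tag{2.6}$$

For $w_e<w\le w_5$, the function $H(w,\cdot)$ is concave on $[0,1)$, positive at $0$, and tends to $-\infty$ at $1$. So it has a unique zero $\theta_0(w)\in(0,1)$, and $H_\theta<0$ there. Put $\theta_2=\theta_0(w_-)$.

These signs show that every orbit of (2.6) in the strip remains in it and converges to $(w_-,\theta_2)$. This holds also for $r=r_c$. For $r<r_c$ the convergence is locally uniform in $r$ and in the initial point, because there are arbitrarily small forward invariant boxes around $(w_-,\theta_2)$.

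The sonic point is $P_2=\{w=w_-,\ \sigma=1-w_-\}$. In the coordinates $(w,N)$, $N=B-S$, the field $V_r=(\Delta_1,\Delta_2)$ reads
$$\dot w=X(E+N),\qquad \dot N=B_w\dot w-2SN.$$
Its Jacobian at $P_2$ has determinant $-2SXE_w$. The identity $H(w_-,\theta_2)=0$ says that $(1,-E_w\theta_2)$ is an eigenvector with eigenvalue $\lambda_+=X(1-\theta_2)E_w$. The other eigenvalue is thus $\lambda_-=-2S/(1-\theta_2)$, and for $r<r_c$
$$k=\frac{\lambda_-}{\lambda_+}=1+\kappa,\qquad \kappa=\frac{H_\theta(w_-,\theta_2)}{E_w(w_-)}>0. \tag{2.7}$$

### 2.3. The inner orbit

With $q=1/S$, system (2.1) becomes
$$w'=\frac{Aq-X}{1-v^2q},\qquad q'=\frac{2q(1-Bq)}{1-v^2q}.$$
The point $(w_e,0)$ is a saddle with eigenvalues $-d$ and $2$. On the branch $q>0$ of its unstable manifold, $w$ and $q$ are analytic functions of $e^{2x}=|Z|^2$, and $q/|Z|^2$ has a positive limit. This gives a real-analytic solution of (1.1) near $Z=0$, with $\hat\rho>0$.

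Conversely, for any profile, $w$ has a limit and $q\to0$ as $x\to-\infty$. The limit must be an equilibrium. So every profile starts along this branch, which is unique up to translation in $x$.

On the branch, $w-w_e=A(w_e)q/(d+2)+O(q^2)$. Hence
$$\theta=\frac{X(S-B)}{A-XB}\to \frac d{d+2}\qquad (x\to-\infty).$$
The branch therefore lies in the strip. It is a graph $\theta_{\rm in}$ over $(w_e,w_-)$, analytic in $(w,r)$, and by (2.5) it reaches $P_2$ at finite $x$ when $r<r_c$. For fixed $w\in(w_e,w_-)$, the analyticity in $r$ holds at $r=r_c$ as well.

### 2.4. The separatrix

Let $J=(1,r_c)\setminus\{r^*\}$. For $r\in J$, the point $(w_s,\theta_0(w_s))$ is a hyperbolic saddle of (2.6). Its unstable manifold gives a solution $\theta_s$ on $(w_-,w_s]$. It is analytic in $(w,r)$, including at $w=w_s$.

By the sign of $H$, any orbit with $w>w_-$ that stays in the strip for all negative times converges to this saddle. So every other solution leaves the strip at some $w_*\in(w_-,w_s)$. It leaves through $\theta=1$ if it lies above $\theta_s$, and through $\theta=0$ if it lies below.

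**Lemma 3.** *A solution above $\theta_s$ continues to an analytic solution of (2.1) for all larger $x$, and satisfies (1.2). A solution below $\theta_s$ has no global $C^1$ continuation.*

*Proof.* In the first case the orbit reaches $S_*=S_1(w_*)$, and $S_*<B(w_*)<(1-w_*)^2$. On the rectangle $-L\le w\le w_*$, $0<S\le S_*$, both $\Delta$ and $B-S$ have positive lower bounds. Moreover $\Delta_1\ge0$ on $w=w_*$, and $\Delta_1<0$ on $w=-L$ if $L$ is large. So the rectangle is forward invariant in $x$, and $\sigma$ decreases exponentially. Since $w'=-w(r-w)/(1-w)+O(S)$, also $w\to0$.

The linear part of (2.1) at $(0,0)$ is $-r\,\mathrm{Id}$. By Poincaré's linearization theorem, $(w,\sigma)$ is an analytic function of $e^{-rx}$ vanishing at $0$. As $\sigma'/\sigma=-r+O(e^{-rx})$, the limit of $e^{rx}\sigma$ is positive. This proves (1.2).

In the second case the orbit reaches $S_*=B(w_*)$, and
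$$S_*>B(w_s)=S_1(w_s)\ge S_1(w_+)=B(w_+)=(1-w_+)^2 .$$
On the triangle $w\ge w_*$, $\sqrt{S_*}\le\sigma\le1-w$ we thus have $w<w_+$. Convexity gives $B(w)\le S_*$ there, so $\Delta_2\le0$. Also $\Delta_1\le X(S_1(w_*)-S_*)\le-c<0$. Hence $w$ and $\sigma$ increase until $\Delta=0$, which happens at finite $x$. At that point $\Delta w'=-\Delta_1$ fails. ∎

## 3. The quantization condition

Let $r\in J$ and $\zeta=w-w_-$. Near $(0,\theta_2)$, equation (2.5) reads $\zeta\theta_\zeta=G(\zeta,\theta)$, where $G=\zeta H/E$ is holomorphic, $G(0,\theta_2)=0$ and $G_\theta(0,\theta_2)=\kappa$.

On a circle $\zeta=\varrho e^{i\phi}$ this is the regular equation $d\theta/d\phi=iG$. By Gronwall's inequality, $\theta_s$ continues along every sufficiently small upper semicircle, with
$$|\theta_s(w_-+\varrho e^{i\phi})-\theta_2|\le C\big(\varrho+|\theta_s(w_-+\varrho)-\theta_2|\big),\qquad0\le\phi\le\pi .$$
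So $\theta_s$ extends holomorphically to a closed upper half-disc punctured at $w_-$. The same holds for every solution in the strip over $w>w_-$. The radius can be chosen locally uniformly in $r$ and in the solution.

Let $\theta^+$ be the resulting complex-valued solution to the left of $w_-$, and put
$$\mathcal Z=\{r\in J:\ \theta^+=\theta_{\rm in}\}.$$
Locally in $J$, for a fixed small $\varrho$, the set $\mathcal Z$ is the zero set of the analytic function
$$m(r)=(\theta^+-\theta_{\rm in})(w_--\varrho). \tag{3.1}$$

Now assume $\kappa>1$. Apply the Poincaré–Dulac theorem to $\zeta\partial_\zeta+G\partial_\theta$, for which the coordinate $\zeta$ is already linearizing. We get a real-analytic coordinate $\eta(\zeta,\theta)$, with $\eta=0$ and $\eta_\theta=1$ at $(0,\theta_2)$, in which
$$\zeta\frac{d\eta}{d\zeta}=\kappa\eta+c_0\zeta^\kappa,\qquad c_0=0\ \text{ unless }\kappa\in\mathbb N. \tag{3.2}$$
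Two solutions on the same side of $0$ differ by a constant multiple of $|\zeta|^\kappa$. So $\eta^+-\eta_{\rm in}=T|\zeta|^\kappa$, where
$$T=T(r)=\lim_{\zeta\uparrow0}|\zeta|^{-\kappa}(\theta^+-\theta_{\rm in}).$$
In particular, $T=0$ if and only if $r\in\mathcal Z$.

**Proposition 4.** *Let $r\in J\setminus\mathcal Z$ and $k(r)>2$. A profile of speed $r$ exists if and only if $e^{-i\pi k}T\in(0,\infty)$. It is then unique and real-analytic, and it satisfies (1.2).*

*Proof.* A profile follows $\theta_{\rm in}$ up to $P_2$, where $w'>0$ by (2.5). Hence $S$ is a smooth function of $w$ near $w_-$. So is $\theta=(S-B)/E$, because $E$ has a simple zero there and $S-B$ vanishes.

Equation (3.2) has a $C^\infty$ solution near $0$ only if $c_0=0$. Such a solution is $\eta_a=C\zeta^\kappa$, with $C=0$ unless $\kappa\in\mathbb N$. Thus a smooth extension $\eta_a$ of $\eta_{\rm in}$ is unique and analytic.

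If this extension exists, then $\eta_a-\eta_s=C'\zeta^\kappa$ for $\zeta>0$, with $C'$ real. Continuing through the upper half-plane gives $T=-e^{i\pi\kappa}C'$, that is,
$$C'=e^{-i\pi k}T.$$
Conversely, suppose $C':=e^{-i\pi k}T$ is real. Then $\eta_s+C'\zeta^\kappa$ is a bounded holomorphic solution in the upper half-disc. It is real for $\zeta>0$ and equals $\eta_{\rm in}$ for $\zeta<0$. By Schwarz reflection it is analytic at $0$, so it extends $\eta_{\rm in}$.

Finally, $C'\ne0$, and the extension lies above $\theta_s$ exactly when $C'>0$. Lemma 3, §2.3 and (2.5) complete the proof. ∎

## 4. Speeds close to 1

**Proposition 5.** *The set $\mathcal Z$ does not accumulate at $r=1$.*

*Proof.* We use the coordinates $(w,\sigma)$ and the flow $\varphi_r^t$ of the polynomial field $V_r$, with complex time.

As $r\downarrow1$ we have $w_e,w_-\to0$ and $P_2\to(0,1)$. For $r=1$,
$$\dot w=w\big((1-w)^2-d\sigma^2\big).$$
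So the complex line $\{w=0\}$ is invariant, and on it $\dot\sigma=\sigma(1-\sigma^2)$. The eigenvalues at $(0,1)$ are $1-d$ and $-2$. Hence $\tau_r=i\pi/\lambda_+(r)$ has a finite limit $\tau_1$. Since $(0,1)$ is an equilibrium, it has a neighbourhood $U\subset\mathbb C^2$ on which $\varphi_r^t$ is defined and jointly continuous for $|t|\le|\tau_1|+1$ and $r$ near $1$.

Fix $\sigma_*\in(\sqrt d/(d+\ell),1)$ such that the triangle $\{\sigma\ge\sigma_*,\ 0\le w\le1-\sigma\}$ lies in $U$. For $r$ near $1$, the separatrix is a complete orbit of $V_r$. Along it, $0<w<1-\sigma$ and $\sigma$ increases from $\sigma_5$ to $1-w_-$. Let $p_r$ be its point with $\sigma=\sigma_*$. The forward orbit of $p_r$ stays in the triangle.

Suppose $r\in\mathcal Z$. By Schwarz reflection, the separatrix and the inner orbit form one analytic curve through $P_2$. On this curve $V_r$ has a simple zero with eigenvalue $\lambda_+$. In a real linearizing coordinate on the curve, $\varphi_r^{\tau_r}$ is multiplication by $-1$. So $\varphi_r^{\tau_r}\varphi_r^t(p_r)$ lies on the inner orbit for large real $t$.

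As a function of $t\ge0$, this point traces an integral curve of $V_r$. By uniqueness, it lies on the inner orbit for $t=0$ too. Therefore
$$w_e<w\big(\varphi_r^{\tau_r}(p_r)\big)<w_- .$$

Assume this happens along a sequence $r\downarrow1$, and let $p$ be a limit point of $p_r$. Then $w(\varphi_1^{\tau_1}(p))=0$. By invariance of $\{w=0\}$, we get $p=(0,\sigma_*)$. The backward $V_1$-orbit of this point tends to $(0,0)$. But the backward orbits of all the $p_r$ stay in $\{\sigma\ge\sqrt d/(d+\ell)\}$. This contradicts continuous dependence over a finite time interval. ∎

## 5. Quasi-analyticity at the degenerate speeds

The saddle degenerates at $r_c$, and also at $r^*$ when $\ell>d$. We treat these situations together, with the following notation.

| Case | Limit speed | $\bar w$ | $b$ | $\xi$ | $p$ |
|---|---|---|---|---|---|
| I, $\ell<d$ | $r_c$ | $w_5$ | $r^*-r$ | $w-\bar w$ | 1 |
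| I, $\ell=d$ | $r_c$ | $w_5$ | $r^*-r$ | $w-\bar w$ | 2 |
| I, $\ell>d$ | $r_c$ | $w_+$ | $\sqrt{r_+-r}$ | $w-\bar w$ | 1 |
| II, $\ell>d$ | $r^*$ | $w_5$ | $r^*-r$ | $\bar w-w$ | 1 |

For small $b>0$ we have $\bar w=w_s$. At $b=0$, $E$ vanishes to order $p+1$ at $\bar w$.

### 5.1. A prepared equation

Near $\xi=b=0$, the functions $\theta_0$ and $\Lambda=E_w-H_\theta(w,\theta_0)$ are holomorphic, and $\Lambda>0$ at the base point. Substitute
$$\theta=\theta_0+E\,(z_0+z),\qquad z_0=-\partial_w\theta_0/\Lambda .$$
Taylor expansion of $H$ at $\theta_0$ turns (2.5) into
$$\frac{dz}{d\xi}=-\frac{z}{\xi\,\Theta}+F,\qquad\Theta=\frac{E}{(w-\bar w)\Lambda}. \tag{5.1}$$
Here $F$ is holomorphic and bounded for $|z|\le2$ and small $(\xi,b)$.

By (2.3) and (2.4), $\epsilon:=\Theta|_{\xi=0}$ has a simple zero at $b=0$ and is positive for small $b>0$. We use $\epsilon$ as the parameter. By (2.4),
$$\Theta=\epsilon+\xi^pg(\xi)+\epsilon\,\xi\,h(\xi,\epsilon),\qquad(-1)^{p-1}g(0)>0,$$
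where $g$ and $h$ are holomorphic and real for real arguments.

Put $\phi_0=0$ if $p=1$, and $\phi_0=5\pi/8$ if $p=2$. Write $\xi=se^{i\phi}$. For small $s$ and $\epsilon$,
$$\operatorname{Re}\Theta\ge\operatorname{Re}\epsilon+cs^p-C|\epsilon|s\qquad(\phi=\phi_0,\ \epsilon\in\mathbb C), \tag{5.2}$$
$$\operatorname{Im}\Theta\ge(cs^p-C\epsilon s)\sin\phi\qquad(\phi_0\le\phi\le\pi,\ \epsilon\ge0). \tag{5.3}$$
For (5.3), we bound the error terms by $|\operatorname{Im}\psi(\xi)|\le|\operatorname{Im}\xi|\sup_{|\xi'|\le s}|\partial\psi(\xi')|$, which holds for holomorphic $\psi$ that are real on $\mathbb R$.

Consider the linear equation $dz/d\xi=-z/(\xi\Theta)$. Along the ray $\phi=\phi_0$ and along circular arcs, respectively,
$$\partial_s\log|z|=-\frac{\operatorname{Re}\Theta}{s|\Theta|^2},\qquad \partial_\phi\log|z|=-\frac{\operatorname{Im}\Theta}{|\Theta|^2}.$$
Take $\operatorname{Re}\epsilon>0$ on the ray, and $\epsilon\ge0$ on the arcs. These rates can be positive only if $p=2$ and $s\le C|\epsilon|$. In that region $|\Theta|\ge|\epsilon|/2$, so the rates are at most $C/|\epsilon|$ and $C$, respectively. Consequently:

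> (∗) The linear propagators are uniformly bounded outwards along the ray, and counterclockwise along the arcs $\phi_0\le\phi\le\pi$.

The only zero of $\Theta$ on these arcs is the endpoint $w=w_-$ in Case I, which we omit.

### 5.2. Continuation of the separatrix

Fix a sufficiently small $\delta>0$; the parameter $\epsilon$ will be small depending on $\delta$. Let $\omega=e^{i\phi_0}$, and let $K$ be the propagator along the ray. By (∗), for $\operatorname{Re}\epsilon>0$ the equation
$$z(s\omega)=\omega\int_0^sK(s,s')\,F\big(s'\omega,z(s'\omega),\epsilon\big)\,ds',\qquad 0\le s\le\delta,$$
is a contraction on $\{\|z\|_\infty\le1\}$. Its solution is $O(s)$ and is holomorphic in $\epsilon$. Set
$$y(\epsilon)=z(\delta\omega).$$

For real $\epsilon>0$ this solution is the continuation of $\theta_s$. Indeed, the function $z$ corresponding to $\theta_s$ is holomorphic at $\xi=0$, and (5.1) forces $z(0)=0$.

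**Case I.** Let $\epsilon>0$. By (∗), $z$ continues from the ray along all the arcs, with $|z|\le C\delta$. This gives a holomorphic solution on the sector $s\le\delta$, $\phi_0\le\phi\le\pi$, with the point $w_-$ removed. It agrees with $\theta_s$ near $\xi=0$, and hence on $(w_-,w_s)$. On $[\bar w-\delta,w_-)$ it therefore extends $\theta^+$. We define
$$M(\epsilon)=(\theta^+-\theta_{\rm in})(\bar w-\delta). \tag{5.4}$$
Then $M(\epsilon)=0$ if and only if $r\in\mathcal Z$.

**Case II.** We also need real $\epsilon<0$, that is, $r>r^*$. The saddle is then at $\xi_+=w_5-w_+>0$. The separatrix has $z(\xi_+)=0$, and $\Theta>0$ on $(\xi_+,\delta]$. Hence $|z|\le C\delta$ on that interval, and we again set $y(\epsilon)=z(\delta)$.

Thus $y$ is defined near $0$ on
$$\Omega=\{\operatorname{Re}\epsilon>0\}\ \text{ in Case I},\qquad \Omega=\{\operatorname{Re}\epsilon>0\}\cup(-\infty,0)\ \text{ in Case II}.$$

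### 5.3. A quasi-analytic class

Let $D_\varrho=\{|\epsilon|<\varrho\}$. Call a function $f$, defined on $\Omega$ near $0$, *tame* if it is holomorphic for $\operatorname{Re}\epsilon>0$ and the following holds. For all small $\varrho$ there are uniformly bounded holomorphic functions $f_\varrho$ on $D_\varrho$ such that
$$|f_\varrho-f_{\varrho'}|\le Ce^{-c/\varrho}\ \text{ on }D_{\varrho'}\quad(\varrho'\le\varrho),\qquad|f-f_\varrho|\le Ce^{-c/\varrho}\ \text{ on }\Omega\cap D_\varrho. \tag{5.5}$$

**Lemma 6.** *The function $y$ is tame.*

*Proof.* Let $s_\varrho=(L\varrho)^{1/p}$, with $L$ a large constant. By (5.2), for $|\epsilon|<\varrho$ and $s_\varrho\le s\le\delta$ on the ray, we have $\operatorname{Re}\Theta\ge cs^p$ and $|\Theta|\le Cs^p$. Hence
$$\operatorname{Re}\frac1{s\Theta}\ge cs^{-p-1}.$$
The solution of (5.1) vanishing at $s_\varrho\omega$ therefore exists up to $\delta\omega$ and is $O(\delta)$. Let $y_\varrho(\epsilon)$ be its final value, which is holomorphic on $D_\varrho$.

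Any two solutions bounded by $1$ on this segment differ at its end by at most
$$2\exp\Big(C\delta-c\int_{s_\varrho}^\delta s^{-p-1}ds\Big)\le Ce^{-c/\varrho}.$$
This gives both inequalities in (5.5). For $\epsilon<0$ in Case II, note that $\xi_+<s_\varrho$, because $\Theta$ does not vanish on the segment. ∎

**Lemma 7.** *The limit $y_0=\lim_{\epsilon\to0}y(\epsilon)$ exists. If $\Psi$ is holomorphic near $(0,y_0)$, then $\Psi(\epsilon,y(\epsilon))$ is tame.*

*Proof.* By (5.5), $y_\varrho(0)$ has a limit $y_0$. Compare $y_\varrho$ with $y_{\sqrt\varrho}$, and apply Cauchy's estimate to the latter. This gives $\sup_{D_\varrho}|y_\varrho-y_0|\to0$. Hence $y\to y_0$, and the functions $\Psi(\epsilon,y_\varrho(\epsilon))$ are defined for small $\varrho$ and satisfy (5.5). ∎

**Lemma 8.** *Let $f$ be tame. Either $f=0$ for all small $\epsilon$ with $\operatorname{Re}\epsilon>0$, or $f(\epsilon)=\epsilon^j(a+O(|\epsilon|))$ on $\Omega$ for some integer $j\ge0$ and some $a\ne0$.*

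*Proof.* Put $\varrho_i=2^{-i}\varrho_0$, $g_0=f_{\varrho_0}$ and $g_i=f_{\varrho_i}-f_{\varrho_{i-1}}$. Then $|g_i|\le e_i:=Ce^{-c2^i}$ on $D_{\varrho_i}$. Define $a_j=\sum_ig_i^{(j)}(0)/j!$. This series converges by Cauchy's estimates.

For small $\epsilon\in\Omega$, choose $N$ with $\varrho_N/4\le|\epsilon|<\varrho_N/2$, and put $q_i=4|\epsilon|/\varrho_i$. Then $q_i\ge1$ for $i\ge N$. For every $n\ge1$:

* $|f-\sum_{i\le N}g_i|\le Ce_Nq_N^n$.
* For $i\le N$, $g_i$ differs from its Taylor polynomial of degree $n-1$ by at most $2e_iq_i^n$.
* For $i>N$, that Taylor polynomial is itself bounded by $2e_iq_i^n$.

Using $2^{in}\le n!\,(2/c)^ne^{c2^{i-1}}$, we obtain
$$\Big|f(\epsilon)-\sum_{j<n}a_j\epsilon^j\Big|\le C\sum_ie_iq_i^n\le C^{n+1}n!\,|\epsilon|^n .$$
If some $a_j$ is nonzero, the second alternative holds.

Otherwise, optimizing in $n$ gives $|f(\epsilon)|\le Ce^{-c/|\epsilon|}$. Then $f(1/s)$ is holomorphic and $O(e^{-c|s|})$ in a closed right half-plane. Such a function vanishes identically, by the Phragmén–Lindelöf theorem [11, §5.8]. ∎

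### 5.4. Finite order of vanishing

**Proposition 9.** *In Case I, $M$ extends holomorphically to small $\epsilon$ with $\operatorname{Re}\epsilon>0$, and $M(\epsilon)=\epsilon^j(a+O(|\epsilon|))$ with $a\neq0$.*

*Proof.* By (∗), for $\epsilon=0$ the solution starting from $y_0=O(\delta)$ exists along the whole arc $s=\delta$. Transport along this arc is therefore holomorphic in the parameter and the initial value near $(0,y_0)$. The value $\theta_{\rm in}(\bar w-\delta)$ is holomorphic near $\epsilon=0$. So $M=\Psi(\epsilon,y(\epsilon))$ with $\Psi$ holomorphic, and $M$ is tame.

Suppose the conclusion fails. By Lemma 8, $\mathcal Z$ contains an interval ending at $r_c$. By analyticity of (3.1), it contains the whole component of $J$ adjacent to $r_c$. If $\ell\le d$, this component is $(1,r_c)$, contradicting Proposition 5.

If $\ell>d$, we get $(r^*,r_c)\subset\mathcal Z$, and we pass to Case II. There $y_0$ is real. For small $\delta$, the point $(\xi,z)=(\delta,y_0)$ lies in the strip at $r=r^*$, with $w>w_-$. Starting from $(\delta,z)$, follow the solution to $w_-+\varrho$, continue along the upper semicircle to $w_--\varrho$, and subtract $\theta_{\rm in}(w_--\varrho)$.

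The node $P_2$ is nondegenerate at $r^*$, so the continuation argument of §3 applies. For a fixed small $\varrho$, it defines a function $\Psi(\epsilon,z)$ holomorphic near $(0,y_0)$. The tame function $\Psi(\epsilon,y(\epsilon))$ equals $m(r)$ for small real $\epsilon$ of either sign. It vanishes for $\epsilon<0$, so by Lemma 8 it vanishes for $\epsilon>0$ too.

By analyticity, $(1,r^*)\subset\mathcal Z$. This again contradicts Proposition 5. ∎

## 6. Proof of Theorem 1

We work in Case I with small $\epsilon>0$. By (2.4) and (2.7), $1/\kappa$ is a holomorphic function of $\epsilon^{1/p}$ with a zero of order exactly $p$. Hence
$$k\asymp\epsilon^{-1},\qquad -dk/d\epsilon\asymp\epsilon^{-2}. \tag{6.1}$$
In particular $k>2$, and Proposition 9 gives $T\ne0$.

**Lemma 10.** *A continuous branch of $\arg T$ has bounded derivative in $\epsilon$.*

*Proof.* Apply Cauchy's estimate to $M/\epsilon^j-a$ on discs of radius $\epsilon/2$. By Proposition 9, $dM/d\epsilon$ and $d(\arg M)/d\epsilon$ are bounded.

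Let $(w_c,\theta_c)$ be the value of $(w_-,\theta_2)$ at $r_c$. There $E_w=0$, $H=0$ and $H_\theta<0$. So there are $\beta,\eta_0>0$ such that, for real $w$ near $w_c$, complex $|\theta-\theta_c|\le\eta_0$ and small $\epsilon$,
$$\operatorname{Re}H_\theta\le-4\beta,\qquad|E_w|\le\beta,\qquad|H(w,\theta_c)|<4\beta\eta_0 .$$
The disc $|\theta-\theta_c|\le\eta_0$ is then forward invariant under (2.6). If $\delta$ was chosen small enough, both $\theta^+$ and $\theta_{\rm in}$ lie in it at $w=\bar w-\delta$. This follows from §5.2 for $\theta^+$, and from §§2.2–2.3 at $r=r_c$ for $\theta_{\rm in}$.

Run (2.6) from $w(0)=\bar w-\delta$ with these two initial values. The initial data have bounded $\epsilon$-derivatives, so the variational equations give
$$|\partial_\epsilon w|+|\partial_\epsilon\theta^+|+|\partial_\epsilon\theta_{\rm in}|\le Ce^{\beta t}.$$
The difference $D=\theta^+-\theta_{\rm in}$ equals $M\exp\int_0^tQ$, where
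$$Q=\int_0^1H_\theta(w,\theta_{\rm in}+sD)\,ds=H_\theta(w,\theta_{\rm in})+D\int_0^1(1-s)H_{\theta\theta}(w,\theta_{\rm in}+sD)\,ds .$$
The first expression gives $|D|\le Ce^{-4\beta t}$ and $|\partial_\epsilon D|\le Ce^{-3\beta t}$. Since $H_\theta(w,\theta_{\rm in})$ is real, the second gives
$$|\operatorname{Im}Q|+|\partial_\epsilon\operatorname{Im}Q|\le Ce^{-3\beta t}.$$
The lemma follows from
$$\arg T=\lim_{t\to\infty}\arg D=\arg M+\int_0^\infty\operatorname{Im}Q\,dt .\qquad ∎$$

By Lemma 10, $\arg T=\pi\vartheta+O(\epsilon)$ for some $\vartheta\in\mathbb R$. By (6.1), the function
$$\psi=k-\pi^{-1}\arg T$$
increases strictly to $+\infty$ as $\epsilon\downarrow0$. For large $n$, let $r_n$ be the unique speed near $r_c$ with $\psi=2n$.

The condition $e^{-i\pi k}T>0$ of Proposition 4 is exactly $\psi\in2\mathbb Z$. This proves (a) and (b). At $r_n$ we have $\epsilon\asymp1/n$ by (6.1), and (c) follows. ∎

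## 7. Proof of Corollary 2

We use the following result of Cao-Labora, Gómez-Serrano, Shi and Staffilani [5, Theorems 1.2 and 1.3].

> Let $d=3$, $1<r<r_c$ and $\ell(r-1)+r>2$. Suppose a profile is such that $\bar U=-wZ$ and $\bar S=\ell|Z|\sigma$ satisfy
> $$\bar S\gtrsim\langle Z\rangle^{1-r},\qquad|\nabla^j\bar U|+|\nabla^j\bar S|\lesssim_j\langle Z\rangle^{1-r-j}\quad(j\ge0),$$
> $$\inf_x\big(v-w'-|\sigma+\sigma'|\big)>0,\qquad\inf_x\big(v-|\sigma+\sigma'|\big)>0. \tag{7.1}$$
> Then there are data as in Corollary 2 whose solution blows up asymptotically to this profile.

The range of Corollary 2 is $\sqrt3<\ell\le3$, so $r_c=r^*$. Take $r=r_n$ with $n$ large. The inequality $\ell(r^*-1)+r^*>2$ is equivalent to $\ell>\sqrt3$. The decay bounds hold because $(w,\sigma)$ is analytic in $|Z|^{-r}$ at infinity.

It remains to prove (7.1). Both expressions tend to $1-w_e$ as $x\to-\infty$ and to $1$ as $x\to+\infty$. So it suffices to prove that they are positive at each point. By (2.1) and (2.2),
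$$\sigma+\sigma'=\sigma f,\qquad f=-\frac P{\ell\Delta},\qquad w'=\ell vf-X .$$

**In the strip.** Here $0<f=X/(X+Y\theta)<1$ and $0<w'<Y$. So it suffices to show that
$$R:=v-w'-\sigma f=h_1-fh_2>0,\qquad\text{where } h_1=v+X,\quad h_2=\ell v+\sigma .$$
At $P_2$ we have $R=(v-\sigma)'>0$, because $\Delta'=-P_ww'/(\ell f)>0$ there.

At a zero of $R$ we have $\sigma'=v-\sigma-w'$. Logarithmic differentiation of $h_1$, $f$ and $h_2$ then gives
$$\frac{R'}{h_1}=w'\Big(\frac2{h_1}-\frac{P_w}P\Big)-1-\frac{(\ell-1)(\sigma-v)\,\sigma f}{h_2\,(v+\sigma)}. \tag{7.2}$$

Consider first a zero with $s=w_--w>0$. There $\sigma>v>s$. From $f=h_1/h_2$ and $\ell\ge1$ we get
$$\sigma-v\le P/h_1\le 2sv/h_1.$$
Since $h_2w'=vY-(\sigma-v)X$ and $Y\ge(3+\ell)s$,
$$h_2(w'-s)\ge2sv-(\sigma-v)(X+s)\ge0 .$$
Also $-P_w/P>1/s$. Because $\sigma f\le v$, the last fraction in (7.2) is at most $2s/h_1$. Thus $R'>0$ at every such zero. As $R>0$ near $x=-\infty$, there are none.

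Now consider a zero with $w_-<w<w_5$. For $r$ near $r^*$ we have $w_5\le(w_-+w_+)/2$, so $P_w/P\ge0$. In this region $w'$ and $\sigma-v$ tend to zero uniformly as $r\uparrow r^*$. Hence (7.2) gives $R'<0$ at every zero. But $R>0$ at the exit point $\theta=1$, where $w'=0$, $f<1$ and $\sigma<v$. So again there are no zeros.

**After the exit.** Let $\mu=w_-/(1-w_-)^2$. We claim that $w>\mu S$; this barrier appears in [4] for $\ell=3$. The claim holds at the exit, and $S$ decreases afterwards. At a first contact we would have $0<w<w_-$ and
$$\Delta\,\big(\log(w/S)\big)'=\Gamma(w):=2B-v(r-w)+(X-2w)/\mu .$$
The quadratic $\Gamma$ vanishes at $w_-$ and has leading coefficient $(\ell+4)/\ell$. At $r=r^*$,
$$\Gamma(0)-\frac{\ell+4}{\ell}w_-^2=\frac{(\sqrt3-1)\ell+6\sqrt3-9}{(\ell+\sqrt3)^2}>0 .$$
So for $r$ near $r^*$ its other root exceeds $w_-$, and $\Gamma>0$ on $(0,w_-)$. This excludes a first contact.

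In particular $w>0$. It follows that $\Delta_1=A-XS\ge0$: this is clear for $w\le w_e$, and for $w>w_e$ we have $S\le S_1(w_*)\le S_1(w)$. Hence $w'\le0$. Since $\sigma<v$, it remains to check that $|f|\le1$.

For $w\ge w_-$, we have $0\le f<1$, because $P\le0$ and $\sigma'<0$. For $0<w<w_-$, the barrier gives
$$\Delta\ge v^2-w/\mu=(w_--w)(1/w_--w),$$
and therefore
$$|f|\le\frac{2(w_+-w)}{\ell\,(1/w_--w)}\le\frac{2w_+w_-}{\ell}=r-1<1 .$$
This proves (7.1) and Corollary 2. ∎
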